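\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumitem,a4wide}
\newcommand{\R}{\mathbb R}\newcommand{\Q}{\mathbb Q}\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}\newcommand{\A}{\mathbb A}
\newcommand{\Qb}{\overline{\mathbb Q}}\newcommand{\bG}{\mathbf G}
\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}\newcommand{\fa}{\mathfrak a}
\newcommand{\fu}{\mathfrak u}\newcommand{\fp}{\mathfrak p}\newcommand{\fm}{\mathfrak m}
\newcommand{\OO}{\mathcal O}\newcommand{\NN}{\mathcal N}\newcommand{\HH}{\mathcal H}
\newcommand{\DD}{\mathcal D}\newcommand{\mm}{\mathbf m}\newcommand{\eps}{\varepsilon}
\newcommand{\Gh}{\widehat G}\newcommand{\Gt}{\widehat G_{\rm temp}}
\newcommand{\pl}{\mu_{\rm pl}}\newcommand{\HS}{{\rm HS}}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}\DeclareMathOperator{\Gal}{Gal}
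\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\setlist[enumerate]{label=(\roman*)}

\begin{document}
\title[Limit multiplicities for non-uniform lattices]{Limit multiplicities for non-uniform arithmetic lattices in varying commensurability classes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove the limit multiplicity property for the lattices $\mathbf H(\OO_F)$, where $\mathbf H$ is any simply connected simple Chevalley group and $F$ runs over the number fields of a fixed signature, and for the maximal non-uniform arithmetic lattices in any semisimple Lie group. For arbitrary sequences of non-uniform congruence lattices we show that the normalised multiplicity of each irreducible unitary representation tends to its formal degree.
\end{abstract}
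\maketitle
\tableofcontents

\section{Introduction}
Let $G$ be a connected linear semisimple Lie group without compact factors. Write $\Gh\supseteq\Gt$ for its unitary and tempered duals, and $\pl$ for the Plancherel measure. A lattice $\Gamma\subseteq G$ defines the measure
\[
\mu_\Gamma=\frac1{\vol(\Gamma\backslash G)}\sum_{\pi\in\Gh}m(\pi,\Gamma)\,\delta_\pi,
\qquad m(\pi,\Gamma)=\dim{\rm Hom}_G(\pi,L^2(\Gamma\backslash G)).
\]
A subset of $\Gh$ is \emph{bounded} if its infinitesimal characters are bounded. A bounded subset of $\Gt$ is \emph{Jordan measurable} if its boundary in $\Gt$ is a null set. A sequence $(\Gamma_j)$ has the \emph{limit multiplicity property} if
\begin{align}
\mu_{\Gamma_j}(A)&\longrightarrow\pl(A)&&\text{for all Jordan measurable }A\subseteq\Gt,\label{lm1}\\
\mu_{\Gamma_j}(A)&\longrightarrow0&&\text{for all bounded }A\subseteq\Gh\setminus\Gt.\label{lm2}
\end{align}
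The problem of establishing this goes back to DeGeorge and Wallach \cite{DW}. For uniform lattices see \cite{De86,ABB,FHR}.

For non-uniform lattices most results concern subgroups of one fixed arithmetic group. Savin \cite{Sa} treated single representations along towers. Finis, Lapid and M\"uller \cite{FLM,FL} treated congruence subgroups under two hypotheses on intertwining operators. These are now known, for example, for ${\rm SL}_n$ and the quasi-split classical groups \cite{GLMS}.

Finis and Lapid expect the property to hold for all sequences of irreducible congruence lattices. At the end of \cite[\S2]{FL} they pose the problem of treating maximal lattices, and families meeting infinitely many commensurability classes. Their example is $\mathbf H(\OO_F)$ for a Chevalley group $\mathbf H$ and a varying number field $F$. Matz \cite{Ma19} solved this for $\mathbf H={\rm SL}_2$. To our knowledge no group of another type has been treated, cf.\ the account in the introduction of \cite{FHR}. In this paper we solve the problem for all types.

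\subsection*{Setup}
Call a lattice $\Gamma\subseteq G$ \emph{admissible} if it is irreducible, non-uniform and arithmetic, and meets the centre of $G$ trivially. The last condition is a normalisation: lattices meeting the centre in a given subgroup $\Theta$ are studied in $G/\Theta$.

An admissible $\Gamma$ determines a simply connected $\Q$-simple group $\bG$ with a finite covering $\bG(\R)\to G$, such that $\Gamma$ is commensurable with the image of $\bG(\Z)$ and $\Ad\Gamma\subseteq\bG^{\rm ad}(\Q)$. It is a congruence lattice if it contains the image of $\bG(\Q)\cap K_f$ for a compact open subgroup $K_f\subseteq\bG(\A_f)$. We say that $\Gamma$ has \emph{parahoric level} if one can take $K_f=\prod_\ell K_\ell$ with every $K_\ell$ parahoric. In other words, $\Gamma$ contains a principal arithmetic subgroup in the sense of \cite{BP}.

A sequence $(\Gamma_j)$ is \emph{Benjamini--Schramm convergent} if for every compact $\Omega\subseteq G$
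\[
\vol\{x\in\Gamma_j\backslash G\mid x^{-1}\Gamma_jx\cap\Omega\not\subseteq\{1\}\}=o(\vol(\Gamma_j\backslash G)).
\]
By a theorem of Fr\k{a}czyk, Hurtado and Raimbault \cite[Theorem A]{FHR}, this holds for every sequence of pairwise non-conjugate congruence lattices.

\subsection*{Results}
\begin{theorem}\label{thmA}
Every sequence of pairwise non-conjugate admissible lattices of parahoric level in $G$ has the limit multiplicity property.
\end{theorem}

Much of the conclusion holds without any condition on the level.

\begin{theorem}\label{thmB}
Let $(\Gamma_j)$ be a Benjamini--Schramm convergent sequence of admissible lattices, for instance any sequence of pairwise non-conjugate admissible congruence lattices. Then:
\begin{enumerate}
\item The relation \eqref{lm2} holds.
\item $\limsup\mu_{\Gamma_j}(A)\le\pl(A)$ for every Jordan measurable $A\subseteq\Gt$.
\item For every $\pi\in\Gh$, the quotient $m(\pi,\Gamma_j)/\vol(\Gamma_j\backslash G)$ tends to the formal degree of $\pi$ if $\pi$ is in the discrete series, and to $0$ otherwise.
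\end{enumerate}
\end{theorem}

Residual representations are non-tempered \cite{Wa}. Hence both theorems also hold for the cuspidal spectrum alone.

\begin{cor}\label{cor}
The limit multiplicity property holds for the following families.
\begin{enumerate}
\item The lattices $\mathbf H(\OO_F)/\Theta$ in $\mathbf H(\R^{r_1}\oplus\C^{r_2})/\Theta$. Here $\mathbf H$ is a simply connected simple Chevalley group, $\Theta$ is a central subgroup, and $F$ runs over the number fields of signature $(r_1,r_2)$ for which $\mathbf H(\OO_F)$ has centre $\Theta$.
\item The maximal irreducible non-uniform arithmetic lattices in $G$, up to conjugacy, if $G$ has trivial centre.
\end{enumerate}
\end{cor}

\subsection*{Further remarks}
\begin{itemize}
\item The usual passage from traces to \eqref{lm1} and \eqref{lm2} relies on Sauvageot's density principle, in whose proof a gap has been reported (see \cite{FHR}). We do not use that principle, nor any hypothesis on intertwining operators.
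\item For congruence lattices of deeper level we do not prove the lower bound in \eqref{lm1} outside the discrete series. The obstacle is that the central characters of the Eisenstein data can then be ramified. We also obtain no rate of convergence.
\end{itemize}

\subsection*{Outline}
Part of our argument resembles the method by which Matz \cite[\S\S6--8]{Ma15} bounds the unipotent term of the trace formula for ${\rm GL}_n$ uniformly in the ground field $F$. She derives an explicit reduction theory from the two-dimensional Hermite constant of $F$, and then bounds the kernel on a Siegel set by comparing a lattice point count with the modulus character. This loses a power of the discriminant, which is too much for our problem. We work over $\Qb$, whose Hermite constant is finite by a theorem of Roy and Thunder. The loss then disappears, and all rational forms of $G$ are treated at once.

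After preliminaries in \S\S\ref{s:not}--\ref{s:rep}, we develop this reduction theory in \S\ref{s:red} and count lattice points in \S\ref{s:nc}. It follows that cusp forms do not lose mass in the cusps. In \S\ref{s:main} we deduce the theorems. There the continuous spectrum is discarded by means of the observation of Lindenstrauss and Venkatesh \cite{LV} that the parameters of an Eisenstein series at two places are related. The non-tempered spectrum is treated in \S\ref{s:nt}, by a higher rank version of the idea of Lax and Phillips \cite{LP} that residual forms give outgoing waves. Corollary \ref{cor} is proved in \S\ref{s:ex}.

\section{Notation}\label{s:not}
Let $N=\dim G$, and let $K\subseteq G$ be a maximal compact subgroup with Cartan involution $\theta$. The Killing form and $\theta$ define a Hermitian norm on $\fg_\C$. Put $\|Y\|_x=\|\Ad(x)^{-1}Y\|$ and $l(x)=\log\|\Ad x\|$ for $x\in G$. We write $R(f)$ for right convolution by $f$.

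Let $\fh$ be the real span of the coroots in the complexification of a maximally split $\theta$-stable Cartan subalgebra. We identify $\fh$ with its dual. Let $W$ be the complex Weyl group, $\Delta$ the set of simple roots, and $\rho$ the half sum of the positive roots. Infinitesimal characters are elements $\nu\in\fh_\C/W$, and real parts are taken with respect to $\fh$.

The \emph{type} of a parabolic subgroup $P$ is the set $I\subseteq\Delta$ of simple roots occurring in its nilradical $\fu=\fu_P$. The sum of the roots in $\fu$ is $2\rho_P$. For $I=\{\alpha\}$ we denote this sum by $\varpi_\alpha$. It is a positive multiple of a fundamental weight.

For a real parabolic subgroup we write $P=MU$ with $M=P\cap\theta P$. Let $\delta_P$ be its modulus character, $W_M\subseteq W$ the Weyl group of $M$, and $H_M:M\to\fa_M\subseteq\fh$ the usual homomorphism to the Lie algebra of the split centre. The Haar measure of $G=PK$ is $d_lp\,dk$, with $d_lp$ a left Haar measure. If $P$ is rational, $\varphi_P(x)$ is the average of $\varphi(ux)$ over $(\Gamma\cap U)\backslash U$.

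Implied constants may depend on $G$ and on the indicated parameters. \emph{They never depend on the lattice.}

\section{Some facts from representation theory}\label{s:rep}
\subsection{Multipliers}
For $\gamma\in C_c^\infty(\fh)$ call $\hat\gamma(\nu)=\int\gamma(H)e^{\langle\nu,H\rangle}dH$ a Paley--Wiener function. If it is $W_M$-invariant, its Taylor polynomials belong to the centre $Z(\fm)$ of the enveloping algebra. So $\hat\gamma$ acts on $Z(\fm)$-finite vectors.

\begin{lemma}\label{pw}
Let $M$ be $G$ or a Levi subgroup as above, and fix a finite set of $(K\cap M)$-types. For $\gamma\in C_c^\infty(\fh)^{W_M}$ there is $F\in C_c^\infty(M)$ which acts on every Harish-Chandra module as $\hat\gamma$ times the projection onto these types. If $\gamma$ is supported in the ball of radius $r$, then $l(m)\ll r$ on $\supp F$. Moreover, $H_M(\supp F)$ lies in the projection of $\supp\gamma$ to $\fa_M$.
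\end{lemma}
On the principal series this follows from Arthur's Paley--Wiener theorem \cite{Ar}, applied to $\ker H_M$ with a parameter in $\fa_M$; see also \cite{De84}. The identity passes to derivatives of the principal series. Every Harish-Chandra module is a subquotient of a finite sum of these \cite{DS}.

For $M=G$, a single type $\tau$ and $h=\hat\gamma$, we denote the function $F$ by $f_{\tau,h}$.

\subsection{Lowest $K$-types}
We use Vogan's classification \cite[Chapters 5, 6]{Vo} in the following form. To each $K$-type $\tau$ belong a cuspidal parabolic subgroup, with split component $\fa$, and a discrete series $\delta$ of its Levi factor, with parameter $\lambda_\tau\perp\fa$. Put $r(\tau)=|\lambda_\tau|$. Only finitely many $\tau$ have $r(\tau)$ below a given bound. A $K$-type of $\pi$ is \emph{lowest} if it minimises $r$.

The irreducible representations with lowest $K$-type $\tau$ are the constituents $\pi(\tau,\zeta)$ of $\Ind(\delta\otimes e^\zeta)$ containing $\tau$, for $\zeta\in\fa_\C$. The representation $\pi(\tau,\zeta)$ determines $\zeta$ up to the Weyl group of $\fa$. It has infinitesimal character $\lambda_\tau+\zeta$ and Hermitian dual $\pi(\tau,-\bar\zeta)$, and it is tempered if and only if $\re\zeta=0$.

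Let $\Xi_\tau\subseteq\fh$ be the $W$-stable set of real parts of the infinitesimal characters of tempered representations containing $\tau$. It is finite and lies in the closed ball of radius $r(\tau)$. A non-tempered representation with lowest $K$-type $\tau$ has $|\re\nu|>r(\tau)$.

\begin{lemma}\label{loc}
Let $\NN$ be a bounded set of infinitesimal characters of non-tempered unitary representations with lowest $K$-type $\tau$. For every $\eps>0$ there is a $W$-invariant Paley--Wiener function $h$ with $|h|\ge1$ on $\NN$ and $\|f_{\tau,h}\|_2\le\eps$.
\end{lemma}
\begin{proof}
We have $\|f_{\tau,h}\|_2^2=\int|h|^2d\mu_\tau$, where $\mu_\tau$ is the image in $\fh_\C/W$ of $\pl$, weighted by the dimension of the $\tau$-isotypic part.

We claim that $\mu_\tau(\overline\NN)=0$. If $\pi(\tau,\zeta)$ is unitary and non-tempered, then $-\bar\zeta=w\zeta$ for some $w\ne1$ in the Weyl group of $\fa$, and $w$ fixes ${\rm Im}\,\zeta$. So the imaginary parts of the points of $\overline\NN$ lie in finitely many subspaces of dimension less than $\dim\fa$. A tempered representation which contains $\tau$ and has infinitesimal character in $\overline\NN$ satisfies $|\re\nu|\ge r(\tau)$. It is therefore some $\pi(\tau,i\zeta')$, with $\zeta'$ in a null set of $\fa$. This proves the claim.

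For large $C$, both $\NN$ and the support of $\mu_\tau$ lie in $\{\nu\mid|\re\nu|\le C,\ \theta\bar\nu\in W\nu\}/W$. On this space the invariant Paley--Wiener functions form a self-adjoint algebra. By Stone--Weierstrass it is dense in $C_0$. Fix $h_0$ in this algebra with $|h_0|\ge1$ on $\NN$. Take $h=h_0h_1$, where $h_1$ is uniformly close to a continuous function with values in $[0,2]$ which equals $2$ on $\NN$ and is supported very near $\overline\NN$.
\end{proof}

\subsection{Induced representations}
For a proper parabolic subgroup $P=MU$ let $a_P$ be the sum of the coroots of the roots in $\fu$. It is a non-trivial central cocharacter of $M$, defined over every field over which $P$ and $M$ are defined.

For real $P$ and $\lambda\in\R$ let $Z(P,\lambda)\subseteq\Gh$ be the set of constituents of all $\Ind_P^G\sigma$, where $\sigma\in\widehat M$ and $\sigma(a_P(t))=t^{i\lambda}$ for $t>0$. Note that $\lambda$ is bounded in terms of the infinitesimal character.

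\begin{lemma}\label{ind}
The set $\{(\pi,\lambda)\mid\pi\in Z(P,\lambda)\}$ is closed in $\Gh\times\R$. Each $Z(P,\lambda)$ is a $\pl$-null set, and in particular contains no discrete series.
\end{lemma}
\begin{proof}
Let $(\pi_n,\lambda_n)\to(\pi,\lambda)$ with $\pi_n\subseteq\Ind\sigma_n$. By \cite{Mi} we may pass to a subsequence along which the characters of the $\sigma_n$ converge to a finite sum of characters of limits $\sigma^i\in\widehat M$ of $(\sigma_n)$. If a $K$-finite test function $f$ acts by zero on all $\Ind\sigma^i$, then
\[
\|\pi(f)\|^2\le\liminf{\rm tr}\,(\Ind\sigma_n)(f^**f)=0.
\]
Hence $\pi$ is a constituent of some $\Ind\sigma^i$, and so $\pi\in Z(P,\lambda)$.

Now let $\pi\subseteq\Ind\sigma$ be tempered. By Frobenius reciprocity the normalised exponents of $\sigma$ are exponents of $\pi$. Their real parts vanish on $\fa_M$, so $\sigma$ is tempered by Casselman's criterion. Thus $\pi\subseteq\Ind(\delta\otimes e^{i\zeta})$ for a discrete series $\delta$ of a Levi subgroup of $M$, with $\zeta$ on the hyperplane $\langle\zeta,a_P\rangle=\lambda$. Such $\pi$ form a null set by Harish-Chandra's Plancherel formula.
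\end{proof}

\section{Reduction theory over $\Qb$}\label{s:red}
In this section and the next, $\Gamma$ is any admissible lattice. Let $\fg_\Q$ be the Lie algebra of the associated group $\bG$. Let $\bG_0$ be the adjoint Chevalley group of the same absolute type, with Lie algebra $\fg_0$ over $\Z$. It depends only on $G$.

\begin{lemma}\label{model}
There are a totally complex Galois extension $E/\Q$, an isomorphism $\fg_\Q\otimes E\simeq\fg_0\otimes E$, and an $\OO_E$-lattice $\mathfrak L\subseteq\fg_\Q\otimes E$ stable under $\Gamma$ and $\Gal(E/\Q)$, such that each completion $\mathfrak L_v$ is a $\bG_0(E_v)$-conjugate of $\fg_0\otimes\OO_v$.
\end{lemma}
\begin{proof}
Start with a Galois field $E$ splitting $\bG$. At almost all primes $\ell$, a fixed model of $\bG^{\rm ad}$ is semisimple over $\Z_\ell$ and its integral points contain $\Ad\Gamma$. There we use its Lie algebra.

Let $\ell$ be one of the remaining primes and fix $v|\ell$. The group $\Gamma\times\Gal(E_v/\Q_\ell)$ acts with bounded orbits on the building of $\bG$ over $E_v$. So it fixes the barycentre of a facet. This point has rational coordinates, and it becomes hyperspecial when we enlarge $E$ to make the ramification index sufficiently divisible (a device used in \cite{Lar}). Let $\mathfrak L_v$ be the Lie algebra of the corresponding adjoint model, and transport it to the other places over $\ell$ by the Galois action. All hyperspecial points are conjugate under $\bG_0(E_v)$.
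\end{proof}

Fix $x\in G$. For every number field $E'\supseteq E$ we equip $\fg_\Q\otimes E'$ with the norms defined by $\mathfrak L$ at the finite places, and with $\|\cdot\|_x$ at each infinite place. A subspace $V\subseteq\fg_\Q\otimes\Qb$ with a basis $Y_1,\dots,Y_n$ over $E'$ has the degree
\[
\deg_xV=-\sum_v\frac{[E'_v:\Q_v]}{[E':\Q]}\log\|Y_1\wedge\dots\wedge Y_n\|_v .
\]
For fixed $x$ the degrees are bounded above. They are Galois invariant, and $\deg_{\gamma x}(\Ad(\gamma)V)=\deg_xV$ for $\gamma\in\Gamma$. Replacing $x$ by $xg$ changes them by $O(l(g))$.

For a Borel subgroup $B$ over $\Qb$ define $H_B(x)$ and $H(x)$ in $\fh$ by
\[
\varpi_\alpha(H_B(x))=\deg_x\fu_{P_\alpha},\qquad\varpi_\alpha(H(x))=\sup_P\deg_x\fu_P\qquad(\alpha\in\Delta).
\]
Here $P_\alpha\supseteq B$ has type $\{\alpha\}$, and $P$ runs over all parabolic subgroups of that type over $\Qb$. Thus $H$ is a continuous function on $\Gamma\backslash G/K$ with $|H(xg)-H(x)|\ll l(g)$. Its values are fixed by the Galois action on the Dynkin diagram of $\bG$.

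\begin{proposition}\label{red}
There is $c_0>0$, depending only on $G$, such that for each $x$ some $B$ satisfies $\alpha(H_B(x))\ge-c_0$ for all $\alpha\in\Delta$. Call such a $B$ reduced at $x$. For reduced $B$ we have $H(x)=H_B(x)+O(1)$, and with $H=H(x)$ the following hold.
\begin{enumerate}
\item If $P\not\supseteq B$ has type $\{\alpha\}$, then $\deg_x\fu_P\le\varpi_\alpha(H)-\alpha(H)+O(1)$.
\item $\deg_xV\le2\rho(H)+O(1)$ for all $V$.
\item Let $P\supseteq B$ have type $I\neq\emptyset$, and put $s=\min_{\alpha\in I}\alpha(H)$. Then $\deg_x\fu=2\rho_P(H)+O(1)$. Proper subspaces of $\fu$ have degree at most $2\rho_P(H)-s+O(1)$. Lines not contained in $\fp$ have degree at most $-s+O(1)$.
\end{enumerate}
\end{proposition}
\begin{proof}
By Lemma \ref{model} and the conjugacy of compact real forms, our norms are the translates of the standard norms on $\fg_0$ by some $g\in\bG_0(\A_E)$. Given $B$, move it to the standard Borel subgroup by some $\gamma\in\bG_0(E')$, and take the Iwasawa decomposition $\gamma g=utk$. Then $H_B(x)=[E':\Q]^{-1}\log|t|+O(1)$.

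In any fixed representation of $\bG_0$, consider a fixed full flag $(V_i)$ stable under the standard Borel subgroup. If $V_i/V_{i-1}$ has weight $\chi_i$, its degree is $\chi_i(H_B(x))+O(1)$. The maps $(V\cap V_i)/(V\cap V_{i-1})\to V_i/V_{i-1}$ do not increase norms. Hence
\begin{equation}\label{flag}
\deg_xV\le\sum_{i:\,V\cap V_i\ne V\cap V_{i-1}}\chi_i(H_B(x))+O(1).
\end{equation}

Choose $B$ with $\rho(H_B(x))$ within $1$ of its supremum, and let $\alpha\in\Delta$. The Levi subgroup with simple root $\alpha$ maps onto ${\rm PGL}_2$, and the image of $ut$ defines a normed adelic plane. Its lines over $\Qb$ correspond to the Borel subgroups $B'$ in the parabolic subgroup generated by $B$ and this Levi subgroup. Up to $O(1)$, the vector $H_{B'}(x)-H_B(x)$ lies in $\R\alpha^\vee$, and $\alpha(H_{B'}(x))$ is the degree of the line minus that of the quotient. By the absolute Minkowski theorem \cite{RT}, every such plane has a line over $\Qb$ for which this difference is bounded below by an absolute constant. Since $\rho(\alpha^\vee)=1$, the choice of $B$ forces $\alpha(H_B(x))\ge-c_0$.

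Now let $B$ be any reduced Borel subgroup. For $P$ of type $\{\alpha\}$, the line $\det\fu_P$ lies in the irreducible subrepresentation of $\bigwedge\fg$ generated by $\det\fu_{P_\alpha}$. It is the highest weight line only if $P\supseteq B$. All other weights are obtained from $\varpi_\alpha-\alpha$ by subtracting simple roots. So \eqref{flag} gives $H(x)=H_B(x)+O(1)$ and (i). Parts (ii) and (iii) follow by applying \eqref{flag} to a flag in $\fg$ passing through $\fu$ and $\fp$.
\end{proof}

Let $I\ne\emptyset$ be Galois stable and put $s_I(x)=\min_{\alpha\in I}\alpha(H(x))$. Suppose that $s_I(x)\ge c_1$, for a large constant $c_1$. By (i), the supremum defining $\varpi_\alpha(H(x))$ is attained at a unique parabolic subgroup for each $\alpha\in I$. Let $P_I(x)$ be the intersection of these subgroups. It contains every Borel subgroup reduced at $x$. By uniqueness it is \emph{defined over $\Q$}, and $P_I(\gamma x)=\gamma P_I(x)\gamma^{-1}$ for $\gamma\in\Gamma$. Write $\bar\varpi_\alpha$ for the average of $\varpi_\beta$ over the Galois orbit of $\alpha$.

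\begin{lemma}\label{move}
There is $c_2\ge c_1$ with the following property. Let $P=P_I(x)$ and $x=pk$ with $p\in P$, $k\in K$. Let $y=upmk$ with $u\in U$, $m\in M$, and suppose that $s_I(x)\ge c_2(1+l(m))$. Then $s_I(y)\ge c_1$, $P_I(y)=P$, $|H(y)-H(x)|\ll1+l(m)$, and
\[
\varpi_\alpha(H(y)-H(x))=\bar\varpi_\alpha(H_M(m))\qquad(\alpha\in I).
\]
\end{lemma}
\begin{proof}
Passing from $x$ to $pmk$ changes all degrees by $O(l(m))$. By Proposition \ref{red}(i) the maximising subgroups stay the same. Their degrees change only at the infinite places, where we average over the Galois conjugates. This gives the last formula when $u=1$.

Next let $B\subseteq P$ be reduced at $pmk$. The group $U$ lies in the unipotent radical of every Galois conjugate of $B$. Hence $H_B(y)=H_B(pmk)$, so $B$ is reduced at $y$ as well.
\end{proof}

\begin{lemma}\label{volume}
For all $H_0\in\fh$,
\[
\vol\{x\in\Gamma\backslash G\mid|H(x)-H_0|\le1\}\ll e^{-2\rho(H_0)}\vol(\Gamma\backslash G).
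\]
Consequently, for $\kappa>0$ and $R\ge0$,
\begin{equation}\label{tail}
\int_{|H(x)|\ge R}e^{2\rho(H(x))-\kappa|H(x)|}dx\ll_\kappa e^{-\kappa R/2}\vol(\Gamma\backslash G).
\end{equation}
\end{lemma}
\begin{proof}
After doubling the radius we may assume that $H_0$ is a value of $H$. Let $c$ be a large constant and $I=\{\alpha\mid\alpha(H_0)>c\}$. If $I$ is empty, $H_0$ is bounded and there is nothing to prove. Otherwise define $A\in\fh$ by $\alpha(A)=\max(\alpha(H_0)-c,0)$. Then $A$ is Galois invariant and $H_0-A$ is bounded.

Let $x$ lie in our set. Put $P=P_I(x)$, write $x=pk$, and let $a=\exp A$ in the split centre of $M$. The point $x'=pa^{-1}k$ does not depend on the choice of $p$; this is the geodesic action of Borel and Serre. Let $B$ be reduced at $x$. Since $A$ is Galois invariant, $H_B(x')=H_B(x)-A$. Thus $B$ is reduced at $x'$, and $P_I(x')=P$ if $c$ is large.

So $x'$ determines $x$. The map $x\mapsto x'$ is $\Gamma$-equivariant and therefore injects our set into $\Gamma\backslash G$. It multiplies $d_lp\,dk$ by $\delta_P(a)=e^{2\rho(A)}$. This proves the first assertion. The second follows by summing over a covering of $\fh$ by unit balls.
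\end{proof}

\section{Estimates for the non-constant terms}\label{s:nc}
\begin{lemma}\label{kernel}
Let $f\in C_c^\infty(G)$, $\varphi\in L^2_{\rm loc}(\Gamma\backslash G)$ and $\psi=R(f)\varphi$. Let $S(x)$ be the integral of $|\varphi|^2$ over $\{y\in\Gamma\backslash G\mid|H(y)-H(x)|\le C_f\}$, for a suitable constant $C_f$. Then
\[
|\psi(x)|^2\ll_fe^{2\rho(H(x))}S(x).
\]
If $s=s_I(x)$ exceeds a constant depending only on $G$, and $P=P_I(x)$, then
\[
|\psi(x)-\psi_P(x)|^2\ll_fe^{2\rho(H(x))-s/N}S(x).
\]
\end{lemma}
\begin{proof}
Write $H=H(x)$. Let $n(x,\lambda)$ be the number of $Y\in\fg$ with $\exp Y\in\Gamma$ and $\|Y\|_x\le\lambda$, where $\lambda\le\lambda_0$ and $\lambda_0$ is a small constant. Cover $\supp f$ by $O_f(\lambda^{-N})$ translates of a ball of radius $\lambda/3$. Cauchy--Schwarz then gives
\begin{equation}\label{cs}
|\psi(x)|^2\ll_f\lambda^{-N}n(x,\lambda)S(x).
\end{equation}

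The characteristic polynomials of the elements of $\Ad\Gamma$ are integral. So the $Y$ being counted are nilpotent and rational. Taking logarithms and using the Killing form of $\fg_0$, we see that they lie in the lattice $L=\fg_\Q\cap b^{-1}\mathfrak L$, for an integer $b$ depending only on $G$.

By Minkowski's second theorem, the number of points of a lattice in the unit ball is $\ll\max_V{\rm covol}(V\cap L)^{-1}$, where $V$ runs over the rational subspaces. The finite places contribute at least $-O(1)$ to the degree computed from a basis of $V\cap L$. Hence ${\rm covol}(V\cap L)^{-1}\ll e^{\deg_xV}$. Proposition \ref{red}(ii) gives $n(x,\lambda_0)\ll e^{2\rho(H)}$, which proves the first bound.

For the second bound put $\lambda=\lambda_0e^{-s/2N}$. By Lemma \ref{move}, the function $H$ varies by $O(1)$ on $Ux$, and $P_I$ is constant there. For $x'\in Ux$ let $\mathcal Y(x')$ be the set of $Y\in\log(\Gamma\cap U)$ with $\|Y\|_{x'}\le3\lambda$.

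Suppose first that some $\mathcal Y(x')$ spans $\fu$. The iterated commutators of the corresponding group elements have size $O(\lambda)$, and they span the steps of the lower central series. By induction along this series, every point of $Ux$ is $\Gamma$-equivalent to a point $x'\exp Y$ with $\|Y\|\ll\lambda$. The first bound, applied to the derivatives of $\psi$, gives $|\psi(x)-\psi_P(x)|^2\ll_f\lambda^2e^{2\rho(H)}S(x)$, as required.

Suppose now that no $\mathcal Y(x')$ spans $\fu$. Proposition \ref{red}(iii) gives $|\mathcal Y(x')|\ll e^{2\rho_P(H)-s}$. The $Y$ counted by $n(x',\lambda)$ span lines of degree at least $-O(1)$, so they lie in $\fp$. Counting in the quotient lattice, the number of their images in $\fg/\fu$ is
\[
\ll\max_{V\supseteq\fu}e^{\deg_{x'}V-\deg_{x'}\fu}\ll e^{2\rho(H)-2\rho_P(H)}.
\]
If $Y$ and $Y'$ have the same image, then $\exp(-Y)\exp(Y')\in\exp\mathcal Y(x')$. Hence $n(x',\lambda)\ll e^{2\rho(H)-s}$. By \eqref{cs}, $|\psi(x')|^2\ll_fe^{2\rho(H)-s/2}S(x)$ on all of $Ux$, which suffices.
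\end{proof}

Define $\xi_x\in L^2(\Gamma\backslash G)$ by $\langle\varphi,\xi_x\rangle=R(f)\varphi(x)$, and let $\xi_x^{\rm cusp}$ be its cuspidal projection. When $|H(x)|$ is large, take for $I$ the set of simple roots which are largest on $H(x)$. Then $s_I(x)\gg|H(x)|$, and we obtain the following.

\begin{cor}\label{cusp}
There is $\kappa>0$, depending only on $G$, such that $\|\xi_x^{\rm cusp}\|^2\ll_fe^{2\rho(H(x))-\kappa|H(x)|}$.
\end{cor}

\section{Spectral measures; proof of Theorems \ref{thmA} and \ref{thmB}}\label{s:main}
From now on $(\Gamma_j)$ is a Benjamini--Schramm convergent sequence of admissible lattices, and $v_j=\vol(\Gamma_j\backslash G)$. Choose $r_j\to\infty$ and measurable sets $X_j\subseteq\Gamma_j\backslash G$ with $\vol(X_j)\sim v_j$, such that $l(x^{-1}\gamma x)>r_j$ for all $x\in X_j$ and $1\ne\gamma\in\Gamma_j$.

\begin{proposition}\label{nt}
The sequence $(\Gamma_j)$ satisfies \eqref{lm2}.
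\end{proposition}

We postpone the proof to \S\ref{s:nt} and deduce the theorems first.

\subsection{Proof of Theorem \ref{thmB}}
Part (i) is Proposition \ref{nt}. For $f\in C_c^\infty(G)$ define finite measures on $\Gh$ by
\[
\mm_j(A)=\frac1{v_j}\int_{X_j}\|{\rm pr}_A\xi_x\|^2dx,\qquad d\mm(\pi)=\|\pi(f)\|_\HS^2\,d\pl(\pi),
\]
where ${\rm pr}_A$ is the spectral projection. They are the spectral measures of the positive functionals
\[
\omega_j(a)=\frac1{v_j}\int_{X_j}\langle R(a)\xi_x,\xi_x\rangle dx,\qquad\omega(a)=\langle R(a)\bar f,\bar f\rangle_{L^2(G)}
\]
on $C^*(G)$. For $a\in C_c^\infty(G)$ and large $j$ the integrand equals $\omega(a)$. Likewise $\|\xi_x\|=\|f\|_2$ on $X_j$. So $\omega_j\to\omega$ weakly, and the total masses converge. The measure of an open set $O$ is the supremum of the functional over the elements $0\le a\le1$ of the ideal belonging to $O$. Therefore
\begin{equation}\label{port}
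\liminf\mm_j(O)\ge\mm(O)\quad(O\text{ open}),\qquad\limsup\mm_j(Z)\le\mm(Z)\quad(Z\text{ closed}).
\end{equation}

Put $d\mm_j'=\|\pi(f)\|_\HS^2\,d\mu_{\Gamma_j}$ on $\Gt$, and extend it by zero. If we integrated over all of $\Gamma_j\backslash G$, the discrete spectrum would contribute exactly $\|\pi(f)\|^2_\HS\,d\mu_{\Gamma_j}$ to $\mm_j$. By Corollary \ref{cusp} and \eqref{tail}, the integral of $\|\xi_x^{\rm cusp}\|^2$ over the complement of $X_j$ is $o(v_j)$. The tempered discrete spectrum is cuspidal \cite{Wa}. Hence
\begin{equation}\label{compare}
\mm_j=\mm_j'+\mm_j^{\rm nt}+\mm_j^{\rm cont}+o(1)
\end{equation}
in total variation. Here $\mm_j^{\rm nt}$ and $\mm_j^{\rm cont}$ are the contributions of the non-tempered discrete spectrum and of the continuous spectrum. By Proposition \ref{nt}, $\mm_j^{\rm nt}$ tends to $0$ on bounded sets.

It follows that $\limsup\mm'_j(Z)\le\mm(Z)$ for closed $Z$. Passing to upper semicontinuous envelopes, we get
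\begin{equation}\label{upper}
\limsup\mm_j'(g)\le\mm(g)
\end{equation}
for every $g:\Gt\to[0,1]$ which is continuous almost everywhere.

Let $A$ be Jordan measurable. Take $f=\sum_\tau f_{\tau,h_0}$, with a finite set of $\tau$ and a function $h_0$ chosen so that $\|\pi(f)\|_\HS\ge1$ on $\overline A$. Near almost every point, $\Gt$ is parametrised by the continuous parameter of a single series of induced representations. So $\|\pi(f)\|_\HS$ is continuous almost everywhere. Now \eqref{upper} with $g_A=1_A\|\pi(f)\|_\HS^{-2}$ gives (ii).

For (iii) only the lower bound for a discrete series $\pi$ remains. By Langlands' decomposition \cite{La}, the continuous spectrum is supported on the union of all $Z(P,\lambda)$. By Lemma \ref{ind} this union is closed and does not contain $\pi$. Choose a bounded open set $O$ disjoint from it with $O\cap\Gt=\{\pi\}$. Then \eqref{port} and \eqref{compare} give $\liminf\mm_j'(\{\pi\})\ge\mm(\{\pi\})$. \qed

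\subsection{Hecke correspondences}
Assume now that the $\Gamma_j$ have parahoric level. We often drop the index $j$.

Let $\Lambda\subseteq\bG(\Q)$ be the preimage of $\Gamma$. By strong approximation, $\Lambda=\bG(\Q)\cap K_f$ for its closure $K_f$, and $K_f$ contains a product of parahoric subgroups. In a simply connected group, parahoric subgroups are self-normalising, and compact subgroups containing them are parahoric. So $K_f=\prod K_\ell$ is itself a product of parahoric subgroups. Each $K_\ell$ is normalised by $\Gamma$.

Fix a prime $p$. Up to isomorphism there are only finitely many pairs $(\bG_{\Q_p},K_p)$. We may therefore assume that this pair does not depend on $j$.

\begin{lemma}\label{hecke}
Let $C\subseteq\bG(\Q_p)\setminus K_p$ and $\Omega\subseteq G$ be compact. Let $\DD_j$ be the image in $G$ of $\bG(\Q)\cap(C\times\prod_{\ell\ne p}K_\ell)$. Then the set of $x$ for which $x^{-1}\Gamma_j\DD_j\Gamma_jx$ meets $\Omega$ has volume $o(v_j)$.
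\end{lemma}
\begin{proof}
Enlarge $C$ so that it is bi-$K_p$-invariant and stable under the normaliser of $K_p$ in $\bG^{\rm ad}(\Q_p)$, which is compact. Then $\Gamma\DD\Gamma=\Gamma\DD$ is a union of at most $b=|K_p\backslash C|$ cosets of $\Gamma$. Define a measure on $G$ by
\[
\sigma_j(B)=\frac1{v_j}\int_{X_j}|x^{-1}\Gamma_j\DD_jx\cap B|\,dx.
\]
For compact $B$ and large $j$ the integrand is at most $b$. For fixed $g$ the sets $X_j$ and $X_jg$ differ by volume $o(v_j)$. So every vague limit of the $\sigma_j$ is finite and invariant under conjugation. Such a measure is supported on the centre. Indeed, the orbits of a unipotent one-parameter group are polynomial curves, so almost all of them are constant by Poincar\'e recurrence, and finitely many such groups generate $G$.

It remains to show that $\sigma_j$ vanishes on a fixed neighbourhood of the centre for large $j$. Suppose that $x\in X_j$, $\gamma\in\Gamma$, $\delta\in\DD$, and that $\Ad(x^{-1}\gamma\delta x)$ is close to $1$. The element $\Ad(\gamma\delta)$ normalises $K_\ell$ for $\ell\ne p$, and it lies in a fixed compact set at $p$. Its characteristic polynomial thus has bounded denominators, and so it equals $(T-1)^N$.

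Hence $\Ad(\gamma\delta)=\Ad u$ for a unipotent $u\in\bG(\Q)$. We have $u\in K_\ell$ for $\ell\ne p$, and $u^n\in K_p$ for an $n$ independent of $j$. So $u^n\in\Lambda$ and $x^{-1}u^nx$ is bounded, which forces $u=1$. But then $\delta$ normalises $K_p$, contrary to $C\cap K_p=\emptyset$.
\end{proof}

\subsection{Proof of Theorem \ref{thmA}}
By \cite[Theorem A]{FHR} the preceding results apply. By Lemma \ref{hecke} and a diagonal argument, we may shrink $X_j$ so that for each $C$ and $\Omega$ it avoids the exceptional set when $j$ is large. We claim that $\mm_j^{\rm cont}(\Gh)\to0$.

For an unramified character $\chi$ of a minimal Levi subgroup of $\bG(\Q_p)$ put
\[
Q_\chi(T)=\prod_P\big(T-\chi(a_P(p))\big),
\]
where $P$ runs over the proper parabolic subgroups over $\Q_p$ containing that Levi subgroup. The coefficients are Weyl invariant regular functions of $\chi$. By Bernstein's description of the centre, they define central elements of the Hecke algebra of $(\bG(\Q_p),K_p)$. These generate a commutative unital $C^*$-algebra $C(Y)$. Each $y\in Y$ gives a monic polynomial $Q_y$. Evaluation of Hecke functions at the identity, with $\vol(K_p)=1$, gives a probability measure $\mu_p$ on $Y$.

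After rescaling, $L^2(\Gamma\backslash G)$ embeds isometrically in the part of $L^2(\bG(\Q)\backslash\bG(\A)/K_f)$ on which $\bG(\R)$ acts through $G$. The algebra $C^*(G)\otimes C(Y)$ acts on this space. So $\omega_j$ extends to this algebra, and $\mm_j$ lifts to a measure on $\Gh\times Y$. By the choice of $X_j$, a non-trivial double coset of $K_p$ contributes nothing to $\omega_j$ for a fixed test function and large $j$. Thus \eqref{port} holds on $\Gh\times Y$, with limit measure $\mm\otimes\mu_p$. Put
\[
Z=\{(\pi,y)\mid\pi\in Z(P,\lambda)\text{ and }Q_y(p^{-i\lambda})=0\text{ for some }P,\lambda\}.
\]
There are finitely many real $P$ up to conjugacy, and for given $y$ only countably many $\lambda$ occur. By Lemma \ref{ind} and Fubini, $Z$ is closed and $(\mm\otimes\mu_p)$-null.

The continuous spectrum is a direct integral of the spaces of $K_f$-fixed vectors in representations $\Ind_P\sigma$. Here $P$ is a proper rational parabolic subgroup and $\sigma$ is an irreducible unitary automorphic representation of its Levi quotient. Each $K_\ell$ contains an Iwahori subgroup. So if fixed vectors exist, each $\sigma_\ell$ is a subquotient of an unramified principal series. Hence $\sigma_\ell(a_P(p))=1$ for $\ell\ne p$, and $\sigma_p(a_P(p))$ is a root of the corresponding $Q_y$. As $a_P(p)$ is rational and central,
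\[
\sigma_\infty(a_P(p))\,\sigma_p(a_P(p))=1.
\]
So the continuous spectrum is supported on $Z$, and the claim follows from \eqref{port}.

Now \eqref{port} and \eqref{compare} give $\liminf\mm_j'(\Gt)\ge\mm(O)$ for every bounded open $O$. Hence $\mm_j'(\Gt)\to\mm(\Gt)$. Applying \eqref{upper} to $g_A$ and to $1-g_A$ proves \eqref{lm1}. \qed

\section{Proof of Proposition \ref{nt}}\label{s:nt}
Residual forms may decay very slowly in the cusps, so we have no analogue of Corollary \ref{cusp} for them. Instead we construct an operator whose eigenvalues on these forms have modulus at least $1$, but which contracts their constant terms in a weighted norm.

\subsection{Choice of a direction}
A bounded set involves only finitely many lowest $K$-types. So we fix one of them, $\tau$. Let $\mathcal F$ be the finite set of $W$-translates of the averages of the $\varpi_\alpha$ over non-empty subsets of $\Delta$.

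\begin{lemma}\label{dir}
For every $C$ there is a finite subset of $\fh$ such that, for each $y\in\fh$ with $r(\tau)\le|y|\le C$, some element $t$ of it satisfies
\begin{equation}\label{good}
\phi(y)<0\Rightarrow\phi(t)<0\quad(\phi\in\mathcal F),\qquad\langle y,t\rangle\ge\langle\xi,t\rangle\quad(\xi\in\Xi_\tau).
\end{equation}
\end{lemma}
\begin{proof}
Choose a finite set of unit vectors such that every $z\ne0$ has the same signs under $\mathcal F$ as some member $e$ with $\langle z,e\rangle\ge|z|/2$. By compactness it suffices to treat $y=y_0+z$ near a given $y_0$. If $z=0$, take $t=y_0$. Otherwise take $t=y_0+\eps e$, where $\eps$ is small in terms of $y_0$ and $|z|\le\eps$.

The first condition holds by continuity if $\phi(y_0)\ne0$, and by the choice of $e$ if $\phi(y_0)=0$. For $\xi\ne y_0$ we have $\langle y_0-\xi,y_0\rangle>0$, because $|\xi|\le|y_0|$. So the second condition holds by continuity. If $\xi=y_0$, then $|y|\ge r(\tau)=|y_0|$. This gives $\langle z,y_0\rangle\ge-|z|^2/2$, and so $\langle z,t\rangle\ge0$.
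\end{proof}

Suppose that the proposition fails. Pass to a subsequence. Then there are $c>0$, a vector $t$, and a set $\NN$ as in Lemma \ref{loc}, represented in $\fh_\C$, with two properties. First, \eqref{good} holds for $y=\re\nu$ and all $\nu\in\NN$. Second, for each $j$ there are $n_j\ge cv_j$ orthonormal $\tau$-isotypic automorphic forms $\varphi\in L^2(\Gamma_j\backslash G)$ with infinitesimal characters $\nu\in\NN$.

Put $d=|W|^2$ and $r=\max_{\xi\in\Xi_\tau}\langle\xi,t\rangle$. Let $z_w(\nu)=e^{\langle\nu,wt\rangle-r}$ for $w\in W$, and $z=z_1$. Let $V$ be the $n_j$-dimensional space spanned by the $\C^d$-valued functions
\[
\Phi=\big(\varphi,z(\nu)\varphi,\dots,z(\nu)^{d-1}\varphi\big).
\]
Fix an invariant Paley--Wiener function $h_0$ with $|h_0|\ge1$ on $\NN$. For an integer $q\ge2d$ define an operator on $V$ by $Z_q\Phi=h_0(\nu)z(\nu)^q\Phi$ on these basis vectors. By \eqref{good} its eigenvalues have modulus at least $1$.

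Reduce $T^q,\dots,T^{q+d-1}$ modulo $\prod_{w\in W}(T-z_w)^{|W|}$. The coefficients are $W$-invariant, so $Z_q$ is convolution by a $d\times d$ matrix of functions $f_{\tau,h}$ which do not depend on $j$. On tempered representations containing $\tau$ all $|z_w|$ are at most $1$, so the coefficients are $O(q^d)$ there. Hence the entries of the matrix have $L^2$-norm $O(q^d)$. From here on constants may depend on $\tau$, $t$ and $h_0$.

\subsection{Weighted norms}
For $\eta,R>0$ let
\[
w_\eta(x)=\exp\big(-\eta\max(|H(x)|-R,0)\big),\qquad\HH_\eta=L^2(\Gamma_j\backslash G,w_\eta\,dx;\C^d),
\]
with norm $\|\cdot\|_\eta$. Convolution by $f\in C_c^\infty(G)$ is bounded on $\HH_\eta$, uniformly in $R$ and $j$. Let $e(x)$ be the squared Hilbert--Schmidt norm of the map $\HH_\eta\to\C^d$, $\Phi\mapsto R(f)\Phi(x)$. For large $j$ we have
\begin{equation}\label{eval}
w_\eta(x)e(x)\ \begin{cases}=d\|f\|_2^2&\text{if }x\in X_j\text{ and }|H(x)|\le R-C_f,\\
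\ll_{f,\eta}1&\text{if }x\in X_j,\\
\ll_{f,\eta}e^{2\rho(H(x))}&\text{for all }x.\end{cases}
\end{equation}
The first two lines hold because $x\supp f$ injects into $\Gamma_j\backslash G$. The third is Lemma \ref{kernel}. By Lemma \ref{volume}, the relative volume of $\{|H|>R-C_f\}$ tends to $0$ as $R\to\infty$, uniformly in $j$.

\begin{lemma}\label{contract}
There are $\eta'>\eta>0$ and $C$ with the following property. For every $q\ge2d$, every $R$ large in terms of $q$, and all large $j$, there is an operator $B$ from $\HH_{\eta'}$ to a Hilbert space such that $\|B\|_\HS^2\le Cq^{2d}v_j$ and
\[
\|Z_q\Phi\|_\eta^2\le e^{-q}\|\Phi\|_\eta^2+\|B\Phi\|^2\qquad(\Phi\in V).
\]
\end{lemma}

This is an inequality of Lasota--Yorke type. We first show how it gives a contradiction.

\begin{proof}[Proof of Proposition \ref{nt}]
Write $n=n_j$. Let $b_1,\dots,b_n$ be the eigenvalues of the form $\|B\Phi\|^2$ on $(V,\|\cdot\|_\eta)$. Since $\|\cdot\|_{\eta'}\le\|\cdot\|_\eta$, their sum is at most $Cq^{2d}n/c$. Suppose that $\eps n$ of them are at most $e^{-q}$. Taking determinants in Lemma \ref{contract} gives
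\[
1\le|\det Z_q|^2\le\prod_i(e^{-q}+b_i)\le(2e^{-q})^{\eps n}(1+Cq^{2d}/c)^n.
\]
So $\eps\ll_c(\log q)/q$. There is thus a subspace $V'\subseteq V$ of codimension $\eps n$ on which
\begin{equation}\label{tight}
\|\Phi\|_\eta^2\le e^q\|B\Phi\|^2.
\end{equation}

By Lemma \ref{loc} choose $f=f_{\tau,h}$ with $|h|\ge1$ on $\NN$ and $d\|f\|_2^2\le c/8$. This choice is independent of $q$ and $R$. Let $A_f$ bound the squared norm of $R(f)$ on $\HH_\eta$ and on $\HH_{\eta'}$. The eigenvalues of $R(f)$ on $V$ have modulus at least $1$. So Schur's inequality gives
\[
n\le\sum_i\|R(f)\Phi_i\|_{\eta'}^2,
\]
where $(\Phi_i)$ is a $\|\cdot\|_{\eta'}$-orthonormal basis of $V$ containing a basis of $V'$. We split the right hand side into three parts, using a parameter $R_1>R$.

The vectors outside $V'$ contribute at most $A_f\eps n$. We fix $q$ so large that this is at most $n/4$.

By \eqref{eval}, the region $|H|\le R_1$ contributes at most
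\[
d\|f\|_2^2v_j+O_f\big(\vol\{|H|>R-C_f\}\big)+o(v_j),
\]
where the implied constant does not depend on $R$ or $R_1$. We fix $R$ so large that this is at most $(c/4+o(1))v_j$.

By \eqref{tight}, the vectors in $V'$ contribute on the region $|H|>R_1$ at most
\[
e^{-(\eta'-\eta)(R_1-R)}A_f\sum_{\Phi_i\in V'}\|\Phi_i\|_\eta^2\le e^{-(\eta'-\eta)(R_1-R)}A_fe^qCq^{2d}v_j.
\]
We fix $R_1$ so large that this is at most $cv_j/4$.

Since $cv_j\le n$, we get $n\le(3/4+o(1))n$ as $j\to\infty$. This is impossible.
\end{proof}

\subsection{Proof of Lemma \ref{contract}}
The constants $\eps_0$ and $c_3$ below are positive and independent of $q$, $\eta$, $R$ and $j$. Call $x$ \emph{far} if $|H(x)|>R+c_3q$, and \emph{near} otherwise. For far $x$ put
\[
I(x)=\{\alpha\in\Delta\mid\alpha(H(x))\ge\eps_0|H(x)|\},\qquad P(x)=P_{I(x)}(x).
\]
The set $I(x)$ is Galois stable. For small $\eps_0$ and large $R$ it contains a root with $\alpha(H(x))\gg|H(x)|$, the implied constant being independent of $\eps_0$.

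\emph{Step 1: a formula for the constant term.}
Let $P$ be a rational parabolic subgroup of type $I$, and put
\[
W_I^-=\{w\in W\mid\bar\varpi_\alpha(wt)<0\text{ for all }\alpha\in I\}.
\]
This set is stable under left multiplication by $W_M$. Let $\varphi$ be one of our forms and let $x=pk$. The function $\psi(m)=\delta_P(m)^{-1/2}\varphi_P(pmk)$ on $M$ has its $(K\cap M)$-types among those of $\tau$. The algebra $Z(\fm)$ acts on it through a quotient of dimension at most $|W|$, whose characters are of the form $w\nu$.

For each character which occurs, Langlands' criterion for square integrability (\cite{La}, \cite[I.4.11]{MW}) gives $\re\bar\varpi_\alpha(w\nu)<0$ for all $\alpha\in I$. Here we use that every exponent along $P$ is the restriction of a cuspidal exponent along a parabolic subgroup contained in $P$. By \eqref{good} we get $w\in W_I^-$. Since $z_w(w\nu)=z(\nu)$, the $W_M$-invariant function
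\[
\prod_{w\in W_I^-}(z(\nu)-z_w)^{|W|}
\]
annihilates $\psi$.

Reduce $T^q,\dots,T^{q+d-1}$ modulo $\prod_{w\in W_I^-}(T-z_w)^{|W|}$. Each coefficient is $W_M$-invariant. It is a combination, of total mass $e^{O(q)}$, of products of between $q-d$ and $q+d$ of the functions $z_w$ with $w\in W_I^-$. Multiply by $h_0$, which acts on $\psi$ by the scalar $h_0(\nu)$, and apply Lemma \ref{pw}. We obtain a matrix valued $F\in C_c^\infty(M)$, independent of $\varphi$, such that
\begin{equation}\label{ct}
(Z_q\Phi)_P(pk)=\int_MF(m)\Phi_P(pmk)\,dm.
\end{equation}
By linearity this holds for all $\Phi\in V$. For $m\in\supp F$ we have
\begin{equation}\label{down}
l(m)\ll q,\qquad-\bar\varpi_\alpha(H_M(m))\gg q\quad(\alpha\in I),
\end{equation}
provided that $h_0$ is the transform of a function of sufficiently small support, as we may assume. The Plancherel formula for $M$ and the bound on the support give $\|F\|_1\le e^{O(q)}$. The constants are uniform in $P$ and $j$, because $\mathcal F$ is finite and there are finitely many real parabolic subgroups up to $K$-conjugacy.

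\emph{Step 2: the height decreases.}
Let $x=pk$ be far, and write $P=P(x)$, $I=I(x)$, $H=H(x)$. Let $y=upmk$ with $u\in U$ and $m\in\supp F$. For $R$ large in terms of $q$, Lemma \ref{move} applies. By \eqref{down}, the vector $D=H(y)-H$ satisfies $|D|\ll q$ and $-\varpi_\alpha(D)\gg q$ for $\alpha\in I$. We have
\[
\langle H,D\rangle=\sum_{\alpha\in\Delta}c_\alpha\,\alpha(H)\,\varpi_\alpha(D)
\]
with constants $c_\alpha>0$. The terms with $\alpha\in I$ are negative, and one of them has size $\gg q|H|$. The other terms are $O(\eps_0q|H|)$. We fix $\eps_0$ so small that $-\langle H,D\rangle\gg q|H|$. For large $R$ it follows that $|H(y)|\le|H|-c_3q$, with a constant $c_3>0$. Hence
\begin{equation}\label{gain}
w_\eta(x)\le e^{-c_3\eta q}w_\eta(y),\qquad P_I(y)=P.
\end{equation}

\emph{Step 3: contraction of the constant terms.}
For rational $P$ of type $I$, put $\Psi^P(y)=w_\eta(y)|\Phi(y)|^2$ if $s_I(y)\ge c_1$ and $P_I(y)=P$, and $\Psi^P(y)=0$ otherwise. Let $x=pk$ be far with $P(x)=P$. By \eqref{ct}, \eqref{gain} and Cauchy--Schwarz,
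\[
w_\eta(x)|(Z_q\Phi)_P(x)|^2\le e^{O(q)-c_3\eta q}\int_M|F(m)|\,(\Psi^P)_P(pmk)\,dm.
\]
Integrate the right hand side over all of $(\Gamma\cap P)\backslash P\times K$. Translation by $m$ changes $d_lp$ by a factor $e^{O(q)}$, and taking constant terms preserves integrals. Then sum over the $\Gamma$-conjugacy classes of $P$. Each $y$ has at most one $P_I(y)$ for each $I$, so
\[
\sum_P\int_{(\Gamma\cap P)\backslash G}\Psi^P(y)\,dy\le2^{|\Delta|}\|\Phi\|_\eta^2.
\]
Therefore
\[
\int_{x\text{ far}}w_\eta(x)|(Z_q\Phi)_{P(x)}(x)|^2dx\le e^{O(q)-c_3\eta q}\|\Phi\|_\eta^2.
\]
The term $O(q)$ does not depend on $\eta$. We fix $\eta$ so large that the factor on the right is at most $e^{-q}/2$ for all $q\ge 2d$.

\emph{Step 4: the remaining terms.}
Put $\eta'=\eta+\eps_0/2N$. Regard $Z_q$ as a convolution operator on all of $\HH_{\eta'}$. Define $B:\HH_{\eta'}\to\HH_\eta$ by
\[
B\Phi(x)=\begin{cases}Z_q\Phi(x)&\text{if $x$ is near},\\ \sqrt2\,\big(Z_q\Phi(x)-(Z_q\Phi)_{P(x)}(x)\big)&\text{if $x$ is far}.\end{cases}
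\]
The asserted inequality on $V$ follows from Step 3. We compute $\|B\|_\HS^2$ by integrating the squared norms of the evaluation maps against $w_\eta$. By \eqref{eval}, the near points contribute
\[
O(q^{2d})v_j+O_q\big(\vol\{|H|>R-O_q(1)\}\big)+o(v_j).
\]
By the second bound of Lemma \ref{kernel}, the far points contribute
\[
\ll_q\int_{|H|>R}\frac{w_\eta(x)}{w_{\eta'}(x)}e^{2\rho(H(x))-\eps_0|H(x)|/N}dx\le\int_{|H|>R}e^{2\rho(H(x))-\eps_0|H(x)|/2N}dx.
\]
By Lemma \ref{volume}, the total is $O(q^{2d})v_j$ once $R$ is large in terms of $q$ and $j$ is large. \qed

\section{Examples; proof of Corollary \ref{cor}}\label{s:ex}
For $\mathbf H(\OO_F)$ we have $\bG={\rm Res}_{F/\Q}\mathbf H$. The groups $K_\ell=\mathbf H(\OO_F\otimes\Z_\ell)$ are parahoric, including at the primes ramified in $F$. A lattice determines its $\Q$-form, so non-isomorphic fields give non-conjugate lattices. Thus Theorem \ref{thmA} gives (i). It applies equally to the groups $\Gamma_0(\mathfrak n)\subseteq\mathbf H(\OO_F)$ with $\mathfrak n$ squarefree, where $F$ and $\mathfrak n$ may vary together.

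By \cite[Proposition 1.4]{BP}, every maximal arithmetic lattice contains a principal arithmetic subgroup. So it has parahoric level, and Theorem \ref{thmA} gives (ii). \qed

Finally, let $G$ have trivial centre, real rank at least two and property (T). Its irreducible lattices are arithmetic by Margulis' theorem, and every sequence of pairwise non-conjugate ones is Benjamini--Schramm convergent by \cite[Theorem 1.5]{ABB}. So Theorem \ref{thmB} holds for every sequence of pairwise non-conjugate irreducible non-uniform lattices in such a group, for example in ${\rm SL}_3(\R)$.

\begin{thebibliography}{GLMS}
\bibitem[ABB]{ABB} M. Abert, N. Bergeron, I. Biringer, T. Gelander, N. Nikolov, J. Raimbault, I. Samet, On the growth of $L^2$-invariants for sequences of lattices in Lie groups, Ann. of Math. 185 (2017).
\bibitem[Ar]{Ar} J. Arthur, A Paley--Wiener theorem for real reductive groups, Acta Math. 150 (1983).
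\bibitem[BP]{BP} A. Borel, G. Prasad, Finiteness theorems for discrete subgroups of bounded covolume in semi-simple groups, Publ. Math. IH\'ES 69 (1989).
\bibitem[DW]{DW} D. DeGeorge, N. Wallach, Limit formulas for multiplicities in $L^2(\Gamma\backslash G)$, Ann. of Math. 107 (1978).
\bibitem[De84]{De84} P. Delorme, Multipliers for the convolution algebra of left and right $K$-finite compactly supported smooth functions on a semi-simple Lie group, Invent. Math. 75 (1984).
\bibitem[De86]{De86} P. Delorme, Formules limites et formules asymptotiques pour les multiplicit\'es dans $L^2(G/\Gamma)$, Duke Math. J. 53 (1986).
\bibitem[DS]{DS} P. Delorme, S. Souaifi, Filtration de certains espaces de fonctions sur un espace sym\'etrique r\'eductif, J. Funct. Anal. 217 (2004).
\bibitem[FL]{FL} T. Finis, E. Lapid, An approximation principle for congruence subgroups II: application to the limit multiplicity problem, Math. Z. 289 (2018).
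\bibitem[FLM]{FLM} T. Finis, E. Lapid, W. M\"uller, Limit multiplicities for principal congruence subgroups of ${\rm GL}(n)$ and ${\rm SL}(n)$, J. Inst. Math. Jussieu 14 (2015).
\bibitem[FHR]{FHR} M. Fr\k{a}czyk, S. Hurtado, J. Raimbault, Benjamini--Schramm convergence of arithmetic locally symmetric spaces, arXiv:2602.01784.
\bibitem[GLMS]{GLMS} I. Glazer, E. Lapid, Z. Mao, M. Shusterman, Linear support bounds for supercuspidal matrix coefficients of $p$-adic groups, arXiv:2611.27688.
\bibitem[La]{La} R. Langlands, On the functional equations satisfied by Eisenstein series, Lecture Notes in Math. 544, 1976.
\bibitem[Lar]{Lar} M. Larsen, Maximality of Galois actions for compatible systems, Duke Math. J. 80 (1995).
\bibitem[LP]{LP} P. Lax, R. Phillips, Scattering theory for automorphic functions, Ann. of Math. Studies 87, 1976.
\bibitem[LV]{LV} E. Lindenstrauss, A. Venkatesh, Existence and Weyl's law for spherical cusp forms, Geom. Funct. Anal. 17 (2007).
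\bibitem[Ma15]{Ma15} J. Matz, Bounds for global coefficients in the fine geometric expansion of Arthur's trace formula for ${\rm GL}(n)$, Israel J. Math. 205 (2015); arXiv:1308.5392.
\bibitem[Ma19]{Ma19} J. Matz, Limit multiplicities for ${\rm SL}_2(\OO_F)$ in ${\rm SL}_2(\R^{r_1}\oplus\C^{r_2})$, Groups Geom. Dyn. 13 (2019); arXiv:1702.06170.
\bibitem[Mi]{Mi} D. Mili\v ci\'c, On $C^*$-algebras with bounded trace, Glasnik Mat. 8 (1973).
\bibitem[MW]{MW} C. M{\oe}glin, J.-L. Waldspurger, Spectral decomposition and Eisenstein series, Cambridge Tracts in Math. 113, 1995.
\bibitem[RT]{RT} D. Roy, J. L. Thunder, An absolute Siegel's lemma, J. Reine Angew. Math. 476 (1996).
\bibitem[Sa]{Sa} G. Savin, Limit multiplicities of cusp forms, Invent. Math. 95 (1989).
\bibitem[Vo]{Vo} D. Vogan, Representations of real reductive Lie groups, Progress in Math. 15, 1981.
\bibitem[Wa]{Wa} N. Wallach, On the constant term of a square integrable automorphic form, in: Operator algebras and group representations II, Pitman, 1984.
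\end{thebibliography}
\end{document}
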